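# Artin $L$-functions and reciprocity for solvable extensions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Class field theory identifies the $L$-function of a one-dimensional Galois representation with that of a Hecke character. Langlands proposed that this identity persists in every dimension, with cusp forms in place of characters. Let $K/k$ be a finite Galois extension of number fields, and let $\rho$ be an irreducible $n$-dimensional complex representation of $\mathrm{Gal}(K/k)$.

**Langlands reciprocity conjecture.** *There is a cuspidal automorphic representation $\pi$ of $GL_n(\mathbb A_k)$ with $L(s,\rho)=L(s,\pi)$.*

Solvable groups are the natural first case, because cyclic base change is available. Langlands [L] and Tunnell [Tu] settled it for $n=2$. Arthur and Clozel [AC] treated nilpotent groups, and Ramakrishnan [R] and Martin [Ma] treated certain four-dimensional families. Wang [Wa], building on work of Lapid and Gan, recently completed the solvable case for $n=3$ and the primitive solvable case for $n=6$. For a general solvable group there is a conditional result of Murty [M]: Selberg's orthonormality conjecture implies Artin's holomorphy conjecture, and it implies reciprocity for every solvable extension of $\mathbb Q$.

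Proofs of Artin's holomorphy conjecture have now been announced; see Liu [Li], who also describes the work of Alpöge and of Chen. We do not use them. Beyond dimension three, holomorphy is not known to give reciprocity, since the converse theorems [CPS] require twists by cusp forms of higher rank.

Our purpose is to remove the hypothesis from Murty's reciprocity theorem. We prove (Theorem 5.3) that **the reciprocity conjecture holds for every solvable extension of $\mathbb Q$**. More generally, it holds whenever $K$ is solvable and Galois over a totally real or CM subfield of $k$. There is no restriction on the dimension or on the complex conjugations.

The obstacle is that cyclic descent determines the Satake parameters at an inert prime only up to roots of unity. In §3 we remove this ambiguity for conjugate self-dual cohomological cusp forms, and obtain their base change along non-normal extensions with solvable closure. The idea is to move the form in an $\ell$-adic family in which its Satake parameters are permuted. In §4 we prove a converse theorem for $GL_n$ that needs twists only by such forms, of rank $2n+1$. Together these give non-normal automorphic induction. In §5, Murty's argument with Brauer induction and orthogonality finishes the proof.

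Several tools are borrowed. The patching of complexes in §3 follows Calegari–Geraghty [CG] and Khare–Thorne [KT], and tensoring with an induced character is a device of Harris [Ha]. The integrals of §4 go back to Gelbart and Piatetski-Shapiro. Poincaré series are a familiar way of prescribing local components. The use of varying auxiliary fields in §5 is in the spirit of Blasius and Ramakrishnan.

## 2. Preliminaries

We write $A_v(\pi)$ for the multiset of Satake parameters of $\pi$ at an unramified place $v$.

**Proposition 2.1** ([AC, Ch. 3], [HT, VII.2.6]). *Let $E'/E$ be cyclic of prime degree $p$. Base change and automorphic induction of isobaric representations exist, and correspond at every place to restriction and induction of parameters. A cuspidal representation of rank prime to $p$ has cuspidal base change. A Galois-invariant cuspidal representation over $E'$ descends to $E$, uniquely up to twist by a character of $\mathrm{Gal}(E'/E)$.*

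**Proposition 2.2** ([JS], [Sh], [GS]). *An isobaric representation is determined by almost all its $A_v$. For unitary cuspidal $\pi,\pi'$, the completed function $L(s,\pi\times\pi')$ satisfies the standard functional equation. At $s=1$ it has a simple pole if $\pi'\cong\pi^\vee$, and is finite and nonzero otherwise. If the ranks differ, it is entire and bounded in vertical strips.*

**Proposition 2.3** ([CHT, 4.1.1, 4.1.2]). *There is a Hecke character of finite order with prescribed finite-order components at finitely many places. There is a solvable Galois extension, linearly disjoint from a given field, with prescribed Galois completions at finitely many places.*

Let $M$ be a CM field with maximal totally real subfield $F$, and let $\mathcal T$ be a finite set of finite places of $M$. Choose a totally real solvable Galois extension $F_1/F$ with the same completions as $M$ below $\mathcal T$ and at the places ramified in $M/F$. Then $M_1=MF_1$ is unramified over $F_1$ at all finite places. The places of $\mathcal T$ split completely in $M_1$, and the places above them are split over $F_1$. We call $M_1$ a *$\mathcal T$-split extension* of $M$. It can be taken linearly disjoint from any given extension of $M$.

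A cuspidal representation $\tau$ of $GL_m(\mathbb A_M)$ is called *polarized* if it is regular algebraic and $\tau^c\cong\tau^\vee$. It is then tempered. After identifying $\overline{\mathbb Q}_\ell$ with $\mathbb C$, it has a Galois representation $r(\tau)$, compatible with the local Langlands correspondence away from $\ell$ ([HT], [Ca]). We write $\bar r(\tau)$ for the semisimplified reduction.

**Lemma 2.4.** *Let $\varphi\ne0$ be a continuous function of moderate growth on $GL_n(M)\backslash GL_n(\mathbb A_M)$. Suppose that it is a spherical Hecke eigenfunction outside a finite set $S$, with parameters $A_v$. Then some isobaric $\pi$ has $A_v(\pi)=A_v$ for all $v\notin S$.*

*Proof.* We may smooth and translate $\varphi$ at $S$. By [MW, I.3.7], some constant term of $\varphi$ pairs nontrivially with a cusp form in a representation $\sigma_1\otimes\dots\otimes\sigma_r$ of the Levi subgroup. The normalized pairing is a continuous function $h\neq0$ on the split centre $\mathbb R^r$. On the span of the translates of $h$, the Hecke relations read
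$$\prod_j\prod_{\beta\in A_v(\sigma_j)}(X-\beta\,t_{v,j})=\prod_{\alpha\in A_v}(X-\alpha).$$
Here $t_{v,j}$ is translation of the $j$th coordinate by a fixed nonzero multiple of $\log Nv$. Thus each $t_{v,j}$ satisfies a polynomial equation.

Take two places of different residue characteristic. Their operators have a common eigenvector in this span. It is an eigenvector for a dense group of translations, so it is an exponential. The displayed identity now shows that $\boxplus_j\sigma_j|\det|^{z_j}$ has the required parameters for suitable $z_j$. ∎

## 3. Non-normal base change

In this section $M/F$ is a CM extension and $K/M$ is solvable and Galois of degree $d$. We let $K^+$ be the normal closure of $K$ over $F$, and $E$ a field between $M$ and $K$. Let $\tau$ be polarized, of odd rank $m$ prime to $d$. Its base change $\tau_K$ is cuspidal.

**Lemma 3.1.** *There is a unique isobaric representation $\tau_E$ of $GL_m(\mathbb A_E)$ with base change $\tau_K$ and central character $\omega_\tau\circ N_{E/M}$. It is cuspidal and regular algebraic.*

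*Proof.* Join $E$ to $K$ by cyclic steps of prime degree. Suppose the lemma holds for the field $E'$ immediately above $E$. By uniqueness, $\tau_{E'}$ is invariant under $\mathrm{Gal}(E'/E)$, so it descends. Since $[E':E]$ is prime to $m$, exactly one descent has the required central character. ∎

Let $v$ be a finite place at which $\tau$ and $K$ are unramified, and let $w\mid v$ be a place of $E$. Let $f$ be the residue degree of $w$ over $v$, and $e$ that of $K$ over $w$. If $A_v(\tau)=\{\alpha_1,\dots,\alpha_m\}$, then
$$A_w(\tau_E)=\{\zeta_i\alpha_i^f\},\qquad \zeta_i^e=1,\qquad \prod_i\zeta_i=1 .$$
We call $\zeta=(\zeta_i)$ a *discrepancy* of $\tau$ at $w$. It is unique if the $\alpha_i^d$ are distinct.

Call a group of matrices *ample* if the centralizers of its regular semisimple elements span the matrix algebra. An ample group is irreducible. For an example, let $m$ be prime and $p\equiv1\pmod m$. Let $\theta$ be a character of $\mathbb Q_p(p^{1/m})^\times$ which is trivial on $p^{1/m}$, on the roots of unity and on $1+\mathfrak p^2$, but not on $1+\mathfrak p$. Then $\rho_{m,p}=\mathrm{Ind}\,\theta$ has trivial determinant. Its inertial image contains a diagonal matrix $\Delta$ with distinct eigenvalues in $\mu_p$, and a monomial matrix $\Sigma$ that induces an $m$-cycle. The elements $\Delta$ and $\Delta^i\Sigma^j$ with $0<j<m$ show that this image is ample, and stays ample modulo every prime not dividing $mp$.

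A place $u$ of $M$ is *special* for $\tau$ if $M_u=\mathbb Q_p$, $u$ is unramified in $K^+$, and the parameter of $\tau_u$ restricted to inertia is a twist of $\rho_{m,p}$.

**Theorem 3.2.** *Suppose that $m>d$ is an odd prime and that $\tau$ has a special place. Then $A_w(\tau_E)=\{\alpha_i^f\}$ for all $v$ and $w$ as above.*

The proof rests on the next proposition, in which $m$ need not be prime.

**Proposition 3.3.** *Let $\ell>2(m+1)$ be a prime not dividing $d\,Nv$, at which $K^+$ and $\tau$ are unramified. Suppose that the inertia groups at certain places, prime to $\ell$ and unramified in $K^+/M$, generate an ample subgroup of the image of $\bar r=\bar r(\tau)$. Then there is $\zeta\in\mu_e^m$ with the following properties.*

(a) *$A_w(\tau_E)=\{\zeta_i\alpha_{\sigma(i)}^f\}$ for every permutation $\sigma$ such that $\alpha_{\sigma(i)}$ and $\alpha_i$ have the same image in $\overline{\mathbb F}_\ell$ for all $i$.*

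(b) *Over a split extension of $M$ there is a polarized $\tau'$, unramified at $v$, with residual representation $\bar r$. Its parameters at $v$ have distinct $d$th powers and, suitably ordered, have discrepancy $\zeta$.*

*Proof.* Replace $M$ by a $\mathcal T$-split extension disjoint from $K^+$, where $\mathcal T$ contains $v$, the places above $\ell$, and the ramified places of $\tau$. The hypotheses persist. By uniqueness, the formation of $\tau_E$ commutes with this change. Let $\mathcal O$ be a sufficiently large $\ell$-adic coefficient ring.

*Step 1: a family through $\tau$.* Descend $\tau$ to the definite unitary group for $M/F$ that is quasi-split at all finite places [La]. Fix a small level, maximal at $v$ and $\ell$, at which $\tau$ occurs. Let $H_0$ be the module of algebraic modular forms of this level and of the weight of $\tau$, localized at $\bar r$. We take crystalline lifts of this weight at $\ell$, unramified lifts at $v$, and arbitrary lifts at the places of the level. We frame at all these places.

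The Taylor–Wiles method ([CHT, §§2.5, 3.4, 3.5], [T, §§4, 6]) gives an integer $g$ and, for each $N$, a set $Q_N$ of $g$ places $\mathfrak q$ of $M$. These satisfy $N\mathfrak q\equiv1\pmod{\ell^N}$, and each has a marked simple eigenvalue of $\bar r(\mathrm{Frob}_{\mathfrak q})$. We require also that $\mathfrak q$ split completely in $K^+/F$ and that all the eigenvalues be distinct.

To see that this is possible, put $L=K^+(\mu_{\ell^N})$, and let $L'/L$ be cut out by $\bar r$. The group $\Gamma=\bar r(G_L)$ contains the given inertia groups, so it is ample. Hence $H^1(\Gamma,\mathrm{ad}\,\bar r)=0$ by the appendix to [T]. The normal subgroup $\mu_{\ell-1}$ of $\mathrm{Gal}(L/F)$ has no invariants on the twisted scalars. So $H^1(\mathrm{Gal}(L'/F),\mathrm{ad}\,\bar r(1))=0$, and a nonzero dual Selmer class $\phi$ is nonzero on $G_{L'}$. By ampleness, some regular semisimple $\bar r(\sigma)$ with $\sigma\in G_L$ has an eigenprojection $\epsilon$ with $\mathrm{tr}(\epsilon\phi(x))\neq0$ for some $x\in G_{L'}$. Then $\mathrm{tr}(\epsilon\phi)$ is nonzero at $\sigma$ or at $x\sigma$. Chebotarev's theorem supplies $\mathfrak q$ as usual.

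Put $\Lambda_N=\mathcal O[(\mathbb Z/\ell^N)^g]$ and $\Lambda=\mathcal O[[\mathbb Z_\ell^g]]$. The method yields Hecke modules $H_N$ with these properties.

1. $H_N$ is free over $\Lambda_N$, and $H_N\otimes_{\Lambda_N}\mathcal O\cong H_0$.
2. For a character $\kappa$ of $(\mathbb Z/\ell^N)^g$, each eigensystem in $H_N\otimes\kappa$ belongs to a polarized $\tau'$ with the weight and residual representation of $\tau$. It is unramified at $v$ and has bounded conductor outside $Q_N\cup Q_N^c$. At $\mathfrak q\in Q_N$ it is a principal series. The marked character is given by $\kappa$ on units, and the others are unramified.
3. Along a subsequence, the $H_N$ and their Hecke matrices converge to a finite free $\Lambda$-module $H_\infty$. After framing variables are adjoined, $H_\infty$ is a module over a power series ring $R_\infty$ over the completed tensor product of the local lifting rings. The ring $\Lambda$ and the coefficients of the Frobenius polynomials act through $R_\infty$. The support is a union of irreducible components of $R_\infty$.

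*Step 2: cohomology over $E$.* The representations $\tau'_E$ have bounded conductor away from $Q_N\cup Q_N^c$, because their base changes to $K$ do. Fix a neat level $U$ for $GL_m/E$, maximal at $w$, that accommodates all of them away from those places. Let $H^*(U)$ be the cohomology of the locally symmetric space, with coefficients in the $\mathcal O$-local system of the weight of $\tau_E$.

Regular algebraic cusp forms contribute to cohomology [Cl], and each of the finitely many eigensystems in $H^*(U)[1/\ell]$ is automorphic [Fr]. Consider Hecke operators $T_1,\dots,T_s$ of two kinds. The first $m$ give the coefficients of the polynomial with roots $A_w$. Each of the others gives, at some unramified place $x$, either the product of $A_x$ or a symmetric function of $A_x^{e_x}$, where $e_x$ is the residue degree of $K$ over $x$. On $\tau'_E$, the eigenvalues of the second kind are fixed polynomials in Frobenius coefficients of $\tau'$. By Lemma 3.1, finitely many operators of the second kind distinguish $\tau_E$ from all other eigensystems in $H^*(U)[1/\ell]$. We include such a set.

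Let $U_0\subset U$ have Iwahori level at the places above $Q_N\cup Q_N^c$. Map $U_0$ onto $(\mathbb Z/\ell^N)^g$ by multiplying the marked diagonal entries above each $\mathfrak q$ and their inverses above $\mathfrak q^c$. The cochains of the resulting cover form a perfect complex over $\Lambda_N$. Localize it for the diagonal Hecke operators at these places, at the ordered residual eigenvalues. Call the result $C_N$. In the situation of (2), $\tau'_E$ occurs in the cohomology of $C_N\otimes\kappa$.

Moreover, $H^*(C_N\otimes_{\Lambda_N}\mathcal O)$ is a Hecke-equivariant direct summand of $H^*(U)$; see [KT, §5]. This is a purely local fact and needs no Galois representations over $E$. Modulo $\ell$, the Iwahori–Hecke algebra is the group algebra of $\mathbb Z^m\rtimes S_m$, and $S_m$ freely permutes the conjugates of our residual character. So the spherical idempotent identifies the localized module with a summand of the spherical one. The integral statement follows by dévissage.

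Minimal free models of the $C_N$ therefore have bounded rank. Along a further subsequence, their differentials and the chain maps $T_i$ converge to those of a finite free complex $C_\infty$ over $\Lambda$. Let $\mathcal Z$ be the set of points $(\kappa,t)$ of $\mathrm{Spec}\,\Lambda[1/\ell][t_1,\dots,t_s]$ with this property: for every $a\in\mathcal O^s$, the number $\sum a_it_i$ is an eigenvalue of $\sum a_iT_i$ on $H^*(C_\infty\otimes\kappa)$. The property says that certain mapping cones are not acyclic, which is a condition of vanishing of minors. Hence $\mathcal Z$ is Zariski closed. For fixed $\kappa$ of finite order, it contains all limits of eigensystems of the $C_N\otimes\kappa$.

We claim:
$$\text{if }(1,t)\in\mathcal Z,\text{ then }t\text{ is an eigensystem of }H^*(U)[1/\ell].\tag{3.1}$$
Indeed, put $T=\sum a_iT_i$, and let $P$ be its characteristic polynomial on $H^*(U)[1/\ell]$. For some $b$ independent of $N$, the map $(\ell P(T))^b$ kills $H^*(C_N\otimes\mathcal O)$. Its square is then null-homotopic, and by compactness it remains so on $C_\infty\otimes\mathcal O$. So $P(\sum a_it_i)=0$. As $\mathcal O^s$ is not a finite union of hyperplanes, (3.1) follows.

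*Step 3: monodromy.* Let $\mathbb T\subset\mathrm{End}_\Lambda(H_\infty)$ be generated over $\Lambda$ by the Frobenius coefficients at $v$ and at the places used in Step 2. Let $\mathbb T_0$ be its quotient by a minimal prime contained in the point defined by $\tau$. Adjoin to $\mathbb T_0$ the universal Satake parameters $\boldsymbol\alpha_i$ at $v$. This gives a local domain $\mathbb B$, finite over $\Lambda$ and containing it.

By (3), $\mathbb T_0$ embeds in the quotient of $R_\infty$ by a minimal prime. Since the unramified lifting ring at $v$ is formally smooth, this quotient has the form $R'[[X_{ij}]]$, with $R'$ a domain of characteristic zero and Frobenius equal to $F_0+(X_{ij})$. We are free to choose the lift $F_0$ of $\bar r(\mathrm{Frob}_v)$. Choose it to have one eigenvalue, and one Jordan block, for each distinct residual eigenvalue.

The characteristic polynomial map is smooth at $F_0$. Over $\mathrm{Frac}(R')[[X_{ij}]]$, the characteristic polynomial is therefore a product of independent generic polynomials, one for each residual eigenvalue. It follows that every $\sigma$ as in (a) is induced by an automorphism of $\mathbb B$ over $\mathbb T_0$. It also follows that the $\boldsymbol\alpha_i^d$ are distinct.

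The points $y$ of $\mathbb B$ over characters $\kappa$ of finite order are Zariski dense. Each is a limit of eigensystems $\tau'_N$ in $H_N\otimes\kappa$, and along a subsequence these have a constant discrepancy. As there are finitely many discrepancies, a single $\zeta$ arises in this way for a Zariski dense set of $y$. Taking such a $y$ with distinct $y(\boldsymbol\alpha_i)^d$, and $N$ large, we obtain (b).

Define $t\in\mathbb B^s$ by prescribing the roots $\zeta_i\boldsymbol\alpha_i^f$ at $w$ and the fixed polynomials at the other places. Then $(y|_\Lambda,y(t))\in\mathcal Z$ for a dense set of $y$, and hence for every point $y$ of $\mathbb B[1/\ell]$. Apply this to a point above $\tau$ and to its translates by the $\sigma$. By (3.1), each $y(t)$ is an eigensystem of $H^*(U)[1/\ell]$. The operators of the second kind force it to be that of $\tau_E$. This proves (a). ∎

*Proof of Theorem 3.2.* After a split extension, we may assume that $v$ is split over $F$. Let $u\mid p$ be the special place.

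Suppose first that the $\alpha_i^d$ are distinct, so that the discrepancy $\zeta$ is unique. Choose a prime $b>p$. Choose a place $u'$, of different residue characteristic from $v$, with $M_{u'}=\mathbb Q_{p'}$ and $p'\equiv1\pmod b$, at which $\tau$ and $K^+$ are unramified. By the Grunwald–Wang theorem there is a totally real cyclic extension $F'/F$ of degree $b$, split below $v$ and $u$, with completion $\mathbb Q_{p'}(p'^{1/b})$ below $u'$. Put $M'=MF'$.

Take an algebraic Hecke character $\chi$ of $M'$ with $\chi\chi^c=1$ and widely spaced infinity type. We may multiply it by $\vartheta/\vartheta^c$ with $\vartheta$ of finite order. In this way we make $\chi$ unramified above $v$ and $u$, and make $\mathrm{Ind}\,\chi$ agree with $\rho_{b,p'}$ on inertia at $u'$. Now fix a large prime $\ell$, and let $v_1,\dots,v_b$ be the places above $v$. Modify $\chi$ again, without changing it above $u$, $u'$ and $\ell$, so that:

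- $\alpha_j\chi(v_j)$ reduces to $1$ in $\overline{\mathbb F}_\ell$ for $1\le j\le m$;
- the $mb$ numbers $(\alpha_i\chi(v_j))^d$ are distinct.

Roots of unity of order prime to $\ell$ achieve the first condition, and those of $\ell$-power order achieve the second.

The representation $\tau^+=\mathrm{AI}_{M'/M}(\tau_{M'}\otimes\chi)$ is polarized of rank $mb$. Inertia at $u$ and $u'$ acts, up to scalars, on the two tensor factors of $r(\tau)\otimes\mathrm{Ind}\,\chi$ separately. The regular elements exhibited earlier have eigenvalue ratios of coprime orders in the two factors. Their tensor products are therefore regular, and the inertia groups generate an ample group. So Proposition 3.3 applies to $\tau^+$.

By Lemma 3.1, $\tau_E^+$ is obtained from $\tau_E$ by the same base change, twist and induction. Its unique discrepancy therefore attaches $\zeta_i$ to $\alpha_i\chi(v_j)$. Apply (a) to the transposition of $\alpha_i\chi(v_i)$ and $\alpha_j\chi(v_j)$. It gives $\zeta_i=\zeta_j$. The common value satisfies $\zeta_1^m=\zeta_1^e=1$, and so equals $1$.

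In general, apply Proposition 3.3 to $\tau$ with $\ell$ large. The places above $u$ are special for the form $\tau'$ in (b). Indeed, the prime-to-$\ell$ part of inertia acts irreducibly, and in the same way, on $r(\tau)$ and $r(\tau')$. By Schur's lemma the two actions of inertia differ by a character. The first case, applied to $\tau'$, gives $\zeta=1$. Now (a) proves the theorem. ∎

## 4. A converse theorem

Let $M/F$ be a CM extension unramified at all finite places. Let $S$ be a finite set of places of $F$ containing those above $2$ and $\infty$. Assume that its finite places split in $M$, and that the ring $O_S$ of $S$-integers of $M$ is principal. Let $q$ be a rational prime outside $S$ that splits completely in $M$. Write $O$ for the integers of $M$, $O_q=O\otimes\mathbb Z_q$, $M_q=M\otimes\mathbb Q_q$ and $\mathbb A=\mathbb A_M$. Fix a nontrivial character $\psi$ of $\mathbb A/M$ that is unramified outside $S$.

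Let $n\ge2$ and $m=2n+1$. Let $\Pi$ be a collection of unramified tempered representations of $GL_n$ at the places of $M$ outside $S$. Suppose that their central characters are the components of a Hecke character $\omega$. Put $\Pi'=\Pi^{c\vee}$, and assume:
$$A_{\mathfrak q}(\Pi)\text{ and }A_{\mathfrak q}(\Pi')\text{ are not proportional, for some }\mathfrak q\mid q.\tag{4.1}$$

Let $G$ be the unitary group of $X\oplus Me_0\oplus X^*$. Here $X=M^n$ and $X^*$ are dual isotropic spaces orthogonal to $e_0$, and $\langle e_0,e_0\rangle=1$. Let $Z$ be the centre of $G$.

For each finite $v\in S$, fix a supercuspidal representation $\sigma_v$ of $G(F_v)\cong GL_m(F_v)$ with trivial central character. Let $\sigma_\infty$ be a generic discrete series representation of $G(F_\infty)$ with trivial central character and very regular parameter. Consider the generic cuspidal representations of $G$ with trivial central character, with these components at $S$, and unramified outside $S$ and $q$. By [La, Cor. 5.3], they have polarized base changes $\tau$ to $GL_m(\mathbb A)$ with the expected local components. Denote the set of these $\tau$ by $\mathcal F(\sigma_\infty)$.

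**Theorem 4.1.** *Suppose that for each sufficiently regular $\sigma_\infty$ there are nonzero functions $a(s),a'(s)$, holomorphic and bounded in vertical strips for $\mathrm{Re}\,s\ge2$, with the following property. For every $\tau\in\mathcal F(\sigma_\infty)$, the function $a(s)L^S(s,\tau\times\Pi)$ is entire and bounded in vertical strips, and for $\mathrm{Re}\,s\le-1$ it equals*
$$\varepsilon_q(s,\tau\times\Pi,\psi)\,a'(1-s)\,L^S(1-s,\tau^\vee\times\Pi^\vee).$$
*Then there is an isobaric $\pi$ with $A_v(\pi)=A_v(\Pi)$ for all $v\notin S$.*

The proof occupies the rest of this section. Let $H$ and $P$ be the stabilizers in $G$ of $e_0$ and of $X$. Both contain $GL_n=GL(X)$. Let $N\subset P$ be the standard maximal unipotent subgroup, and $N_n=N\cap GL_n$. For $u\in X$, let $[u]$ be the standard element of the unipotent radical of $P$ taking $e_0$ to $e_0+u$.

Let $e_n$ be the row $(0,\dots,0,1)$. Extend the usual generic character of $N_n$ to $N$ by $\psi([u])=\psi(e_nu)$. Let $\mathbf K_v$ be the standard maximal compact subgroups, and put
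$$J_k=\{g\in\mathbf K_q: ge_0\equiv e_0\bmod q^k\}.$$
Let $W_\Pi$ be the normalized spherical $\psi^{-1}$-Whittaker function of $\Pi$ on $GL_n(\mathbb A^S)$. Write $\delta_G,\delta_H$ for the modulus characters of the Borel subgroups. On the diagonal torus of $GL_n$ we have $\delta_G/\delta_H=|\det|$.

For a parameter $Y>0$, put
$$V_Y(y)=\frac1{2\pi i}\int_{(2)}Y^se^{(s-1/2)^2}a(s)L^S(2s,\Pi,\mathrm{As})\,y^{s+(n-1)/2}\,ds .$$
Define $V'_Y$ in the same way with $Y^{1-s},a',\Pi'$. Both are $O_\sigma(y^\sigma)$ for every $\sigma\ge n+2$, with polynomial dependence on $Y^{\pm1}$. After multiplying $a$ and $a'$ by exponentials, we may assume $V_1(1)\neq0$.

Let $\varphi$ be a bounded function on $N(F)\backslash G(\mathbb A_F)$, right invariant under $J_k$ and under the other $\mathbf K_v$ with $v\notin S$. Let $W_\varphi$ be its Whittaker coefficient, and set
$$I(\varphi)=\sum_tW_\varphi(t)\,\delta_H(t)^{-1}\big(W_\Pi(t)V_Y(|\det t|)-W_{\Pi'}(t)V'_Y(|\det t|)\big).\tag{4.2}$$
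Here $t$ runs over the diagonal matrices in $GL_n(\mathbb A^S)$ modulo units. Only those $t$ with $q^kt$ integral contribute, so the sum converges absolutely.

**Lemma 4.2.** *If $\varphi$ is a cusp form with trivial central character and components $\sigma_v$ at $S$, then $I(\varphi)=0$.*

*Proof.* We may assume that $\varphi$ lies in an irreducible generic representation, with base change $\tau$. For $v\notin S$ and a local Whittaker function $W$, put
$$z_v(s)=\frac{L(2s,\Pi_v,\mathrm{As})}{L(s,\tau_v\times\Pi_v)}\sum_tW(t)W_\Pi(t)\delta_H(t)^{-1}|\det t|^{s+(n-1)/2}.$$
Define $z_v'$ likewise with $\Pi'$. The sum is the Rankin–Selberg integral over $(N\cap H)\backslash H$ with the spherical section. For the normalized spherical $W$ we have $z_v=z_v'=1$ [BS]. At the split places $v\mid q$, the local functional equation and the identification of its gamma factor [CW, §§1–2] give
$$z'_v(1-s)=\varepsilon_v(s,\tau\times\Pi,\psi)\,z_v(s).$$
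By temperedness, both rational functions are holomorphic for $\mathrm{Re}\,s>0$. Hence they are Laurent polynomials in $q^{-s}$.

The two halves of (4.2) are now the integrals of
$$Y^se^{(s-1/2)^2}a(s)L^S(s,\tau\times\Pi)\prod_{v\mid q}z_v(s)$$
over $\mathrm{Re}\,s=2$ and over $\mathrm{Re}\,s=-1$. They are equal by Cauchy's theorem. ∎

We apply this to Poincaré series. For an adelic vector, or a matrix over $M_S$ or $M_q$, let $\|\cdot\|$ be the product of the maximum norms over the relevant places of $M$. This is invariant under $Z$. For $x\in GL_n(M_S)$, we take the norm of its image in $G$.

Let $D$ be large. If $\sigma_\infty$ is regular enough, the matrix coefficients $\Phi_S$ of $\bigotimes_{v\in S}\sigma_v$ formed from $\mathbf K_\infty$-finite vectors are $O(\|y\|^{-D})$ [TV]. By genericity we can choose one with $\int_{N(F_S)}\Phi_S\psi^{-1}\neq0$ (for the real places, see [W, Ch. 15]). Below, **$A$ denotes exponents independent of $D$**. The exponents $C$ and the implied constants may depend on $D$.

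Let $x\in GL_n(M_S)$, and let $u_S$ lie in a bounded fundamental domain $\mathcal D$ for $M_S^n/O_S^n$. Let $g\in SL_n(M_q)$ and $u\in O_q^n$. Put
$$\Phi(y)=\Phi_S(x^{-1}[u_S]^{-1}y_S)\,\mathbf 1_{[u]gJ_kZ}(y_q)\prod_{v\notin S,\,v\nmid q}\mathbf 1_{\mathbf K_vZ}(y_v),\qquad \varphi(y)=\sum_{\delta\in Z(F)\backslash G(F)}\Phi(\delta y).$$
For $B\geq1$, the number of nonzero terms with $\|(\delta y)_S\|\le B$ is $O((B\|g\|)^A)$, uniformly in $y$. This is because the quotient of two such $\delta$ has height $O((B\|g\|)^A)$. Consequently,
$$\sum_{\|(\delta y)_S\|\ge B}|\Phi(\delta y)|\ll\|x\|^C\|g\|^AB^{-D/2},\tag{4.3}$$
and the full sum is $O(\|x\|^C\|g\|^A)$. Thus $\varphi$ is a bounded automorphic form. It is cuspidal, and Lemma 4.2 applies to it.

Write $\varphi=\varphi_1+\varphi_2$, where $\varphi_1$ is the sum over $\delta\in Z(F)\backslash P(F)$. Take $Y=|\det x|^{-1}$, and put
$$\Psi(y)=|\det y|^{-1}V_1(|\det y|^{-1})\int_{N(F_S)}\Phi_S(y^{-1}\nu)\psi^{-1}(\nu)\,d\nu\qquad(y\in GL_n(M_S)).$$
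Then $\Psi(1)\ne0$. For $B=u+q^kgO_q^n$, write $\widehat B(\xi)=\int_B\psi_q(-\xi u')\,du'$.

**Lemma 4.3.** *There is a function $\Psi'_x$, independent of $g,u,k$, such that*
$$I(\varphi_1)=|\det x|^{(n+1)/2}\sum_\gamma\psi_S(-\xi u_S)\widehat B(\xi)\big(\Psi(\gamma x)W_\Pi(\gamma g)-\Psi'_x(\gamma)W_{\Pi'}(\gamma g)\big).$$
*The sum is over the $\gamma\in N_n(M)\backslash GL_n(M)$ with $\xi=e_n\gamma\in O_S[1/q]^n$. Both parts converge absolutely, locally uniformly in $x$.*

*Proof.* Unfolding gives
$$W_{\varphi_1}(t)=\sum_\gamma\int_{N(\mathbb A_F)}\Phi(\gamma^{-1}\nu t)\psi^{-1}(\nu)\,d\nu,$$
and each integral factors over the places. At $q$, write $\gamma g=\nu_0t_0k_0$ in Iwasawa coordinates. The local integral vanishes unless $t=t_0$ modulo units. In that case it is $\psi_q(-\xi u)\psi^{-1}(\nu_0)$ times the integral of $\psi^{-1}$ over $t(N\cap J_k)t^{-1}$.

For $t$ in the support of the Whittaker function, the last integral equals $\delta_G(t)\,\mathrm{vol}(q^kO_q^n)$ if $q^k\xi g$ is integral, and $0$ otherwise. The other places outside $S$ give the same answer with $g=1$, $u=0$, $k=0$. Substitute in (4.2), and use $\delta_G/\delta_H=|\det|$ and the product formula. The convergence follows from (4.3) and the decay of $V_Y,V'_Y$. ∎

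For $x\in GL_n(\mathbb A)$ and a nonzero row $\xi\in M^n$, define
$$\mathcal W_x(\xi)=\sum_{e_n\gamma=\xi}\Psi(\gamma x_S)W_\Pi(\gamma x^S),$$
with $\gamma$ taken modulo $N_n(M)$. We have
$$\mathcal W_{\delta x}(\xi)=\mathcal W_x(\xi\delta),\qquad \mathcal W_x(c\xi)=\omega_S(c)^{-1}\mathcal W_{xc_S}(\xi)\tag{4.4}$$
for $\delta\in GL_n(M)$ and $c\in M^\times$. Since $O_S$ is principal, these identities reduce convergence to Lemma 4.3. They also allow us to assume $x\in GL_n(M_S)$, as we do until the last paragraph of the proof. Define a distribution on $O_q^n$ by
$$\Theta(B)=\sum_{0\neq\xi\in O_S[1/q]^n}\mathcal W_x(\xi)\,\psi_S(-\xi u_S)\,\widehat B(\xi).$$

We shall show that $\Theta$ is concentrated at rational points. The *size* of a vector over $O$ is the largest archimedean absolute value of its entries. Let $\mathcal R_k$ be the set of points $b/h\in O_q^n$, where $b\in O^n$ and the integer $h\geq1$ have size at most $q^{k/10}$. For large $k$, distinct points of $\mathcal R_{k+1}$ are incongruent modulo $q^k$. A ball $u+q^{2k}O_q^n$ is *minor of order $k$* if it does not meet $\mathcal R_k+q^kO_q^n$.

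**Lemma 4.4.** *Given $A_0$, if $D$ is large enough, then $\Theta(B)\ll\|x\|^Cq^{-A_0k}$ for every minor ball $B$ of order $k$.*

*Proof.* We may assume that $k$ is large. Let $B=u+q^{2k}O_q^n$, $r=\lfloor\epsilon k\rfloor$ and $R=q^r$. A *relation* is a pair $(c,\lambda)\in O\times O^n$, of size at most $R^{A_1}$, with $c+\lambda u\in q^{2k}O_q$. The constant $A_1$ is fixed below and does not depend on $\epsilon$ or $D$.

Choose $\epsilon$ small in terms of $A_1$. If the rows $\lambda$ of the relations spanned $M^n$, Cramer's rule would place $u$ in $\mathcal R_k+q^kO_q^n$. So these rows lie in a hyperplane $\mathcal H$. Choose $\kappa\in SL_n(O_q)$ such that the rows in $\mathcal H\kappa$ have first coordinate zero.

Put $a_0=\mathrm{diag}(q^{n-1},q^{-1},\dots,q^{-1})$. We claim that there are constants $c_j$ and elements $g_j=\kappa\nu_ja_0^rh_j$ of $SL_n(M_q)$ such that
$$\sum_jc_jW_\Pi(\,\cdot\,g_j)=W_\Pi,\qquad\sum_jc_jW_{\Pi'}(\,\cdot\,g_j)=0,\qquad\sum_j|c_j|\ll R^A.\tag{4.5}$$
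Here the $h_j$ lie in a fixed finite set. Each $\nu_j$ is integral and unipotent, and differs from the identity only in its first row.

By (4.1), some spherical Hecke operator $T$ of $SL_n(M_q)$ fixes $W_\Pi$ and kills $W_{\Pi'}$. Consider the Iwahori-fixed vectors in the $SL_n(M_q)$-span of $W_\Pi$. They form a finite-dimensional space, on which the Iwahori–Hecke operator $U$ of $a_0$ is invertible. Write
$$W_\Pi=\kappa\,U^r(U^{-r}W_\Pi),$$
and expand $U^{-r}W_\Pi$ in a fixed basis. Its coefficients are $O(R^A)$, and each basis vector is a combination of translates of $TW_\Pi$. Finally, $U^r$ is a sum of $O(R^A)$ translations by elements $\nu a_0^r$. This proves (4.5).

Take $k'=2k+nr+O(1)$ large enough that every $q^{k'-2k}g_j^{\pm1}$ is integral. For each $j$, split $B$ into $O(R^A)$ cosets $u'+q^{k'}g_jO_q^n$, and form the Poincaré series with data $(g_j,u',k')$. By Lemmas 4.2 and 4.3 and by (4.5),
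$$|\det x|^{(n+1)/2}\,\Theta(B)=-\sum_{j,u'}c_jI(\varphi_2).$$
It suffices to prove $I(\varphi_2)\ll\|x\|^Cq^{Ak}R^{-D/4n}$.

In (4.2), the terms with $|\det t|<R^{-1/2}$ satisfy this bound, by the rapid decay of $V_Y$ and $V'_Y$ at $0$. The remaining terms are $O(q^{Ak})$ in number, and their weights are $O(\|x\|^Cq^{Ak})$. By (4.3), it is enough to prove the following assertion. *If $y=\delta\nu t$ lies in the support of $\Phi$, where $\delta\in G(F)\smallsetminus P(F)$, $\nu\in N(\mathbb A_F)$ and $|\det t|\ge R^{-1/2}$, then $\|y_S\|\ge R^{1/2n}$.*

Suppose not. Put $X'=\delta X\ne X$, and write $\mathbf p(\cdot)$ for the Plücker vector of a rational subspace. We have $\|y^{-1}\mathbf p(X')\|=|\det t|^{-1}$. Outside $S$, the element $y$ lies in $[u']g_j\mathbf K^SZ$. Therefore
$$\|g_j^{-1}[u']^{-1}\mathbf p(X')\|\ll\|y_S\|^n|\det t|^{-1}\le R.\tag{4.6}$$
In particular $X'$ has height at most $R^A$. By Minkowski's theorem it has an integral basis of size at most $R^{A_1}$. This defines $A_1$.

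Now $\nu te_0$ is orthogonal to $X$, so $ye_0$ is orthogonal to $X'$. At $q$, the vector $ye_0$ is a scalar multiple of a vector congruent to $e_0+u$ modulo $q^{2k}$. So each basis vector $z$ of $X'$ gives a relation, through $\langle e_0+u,z\rangle=c+\lambda u$. Let $L$ be the span of these rows $\lambda$. Then $L\subset\mathcal H$. Because $X'$ is maximal isotropic, $X\cap X'$ is the annihilator of $L$, and so $L\neq0$.

Give $X,e_0,X^*$ the weights $1,0,-1$. The component of lowest weight in $\mathbf p(X')$ is $\mathbf p(X\cap X')\wedge\mathbf p(L)$. It is unchanged by $[u']^{-1}$, and $g_j$ preserves weights. Since $\det g_j=1$, duality bounds the left side of (4.6) below by a constant times $\|\mathbf p(L)g_j\|^2$. But $\nu_j$ fixes every row of $L\kappa$, and $a_0^r$ multiplies each of them by $q^{-r}$ at the places above $q$. Hence $\|\mathbf p(L)g_j\|\gg R$. This contradicts (4.6) when $k$ is large. ∎

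*Completion of the proof of Theorem 4.1.* Take $A_0=2n[M:\mathbb Q]+1$. The sum of $|\Theta(B)|$ over all minor balls of order $k$ is then $O(\|x\|^Cq^{-k})$.

Define $c_k(u)=\Theta(u+q^kO_q^n)$ for $u\in\mathcal R_k$, and $c_k(u)=0$ for all other $u\in M^n$. For $u\in\mathcal R_k$, the shell between the balls of levels $k$ and $k+1$ about $u$ is a union of minor balls of order $k+1$. For $u\in\mathcal R_{k+1}\smallsetminus\mathcal R_k$, the ball $u+q^{k+1}O_q^n$ is a union of minor balls of order $k$. Thus $c_k$ converges in $\ell^1(M^n)$ to a function $c$ of norm $O(\|x\|^C)$. The convergence is locally uniform in $x$ and $u_S$.

It follows that $\Theta=\sum_uc(u)\delta_u$, where $\delta_u$ is the point mass at $u$. Fourier inversion gives, for nonzero $\xi\in O_S[1/q]^n$,
$$\mathcal W_x(\xi)=\sum_{u\in M^n}\psi_q(\xi u)\int_{\mathcal D}c(u;x,u_S)\,\psi_S(\xi u_S)\,du_S ,$$
with $\mathcal D$ given volume one. Since $\xi u$ is rational, $\psi_q(\xi u)$ is the product of the $\psi_v(-\xi u)$ over $v\nmid q$. The right side is therefore the restriction of a function $\widetilde{\mathcal W}_x$ on $(\mathbb A^q)^n$. This function is jointly continuous in $(x,\xi)$ and is $O(\|x\|^C)$.

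By strong approximation there are $c_i\in M^\times$ tending to $1$ in $M_S$ and to $0$ in $\mathbb A^{S,q}$. For any nonzero $\xi\in M^n$, (4.4) gives
$$\mathcal W_x(\xi)=\lim_i\mathcal W_x(c_i\xi)=\widetilde{\mathcal W}_x(\xi_S,0).$$
So $\mathcal W_x$ extends to a continuous function on $M_S^n$. By (4.4), the same holds for every $x\in GL_n(\mathbb A)$.

For $\eta\in M_S^n$, put $\varphi_\eta(x)=\mathcal W_x(\eta x_S^{-1})$. This function is continuous and of moderate growth, and it is left $GL_n(M)$-invariant by (4.4). Outside $S$ it has the Hecke eigenvalues of $W_\Pi$. The mirabolic sum $x\mapsto\mathcal W_x(e_n)$ has Whittaker coefficient $\Psi(x_S)W_\Pi(x^S)$, which is nonzero at $x=1$. Hence some $\varphi_\eta$ is nonzero, and Lemma 2.4 completes the proof. ∎

## 5. Langlands reciprocity conjecture

In the next two lemmas, $M/F$ is a CM extension unramified at all finite places, and $K/M$ is solvable and Galois. We assume that the places of $M$ above $2$, and those ramified in $K$, are split over $F$. All other finite places are called *good*. An isobaric representation is *trivialized* by $K$ if its base change to $K$ is a sum of trivial characters. Its Satake parameters at good places are then roots of unity.

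**Lemma 5.1.** *Let $M\subset E\subset K$, and let $\pi$ be an isobaric representation over $E$ trivialized by $K$. There is an isobaric representation over $M$ whose parameter at every good place is induced from the parameters of $\pi$.*

*Proof.* Let $\Pi_0$ be the collection of induced parameters, and let $n_0$ be its rank. Choose $j>n_0$ such that $m=2(n_0+j)+1$ is a prime exceeding $[K:M]$. Let $\widetilde K$ be the normal closure of $K$ over $\mathbb Q$. Take a cubic Dirichlet character $\eta_0$ whose conductor is a prime $p_0$ split completely in $\widetilde K$. Put $\eta=\eta_0\circ N_{M/\mathbb Q}$ and $\Pi=\Pi_0\oplus\eta^{\oplus j}$.

Choose $S$ as in §4, containing the places ramified in $K$ and those above $p_0$. Include a place above a prime $p\equiv1\pmod m$ split completely in $\widetilde K$, and let $\sigma_v$ have parameter $\rho_{m,p}$ there. We can arrange that $S$ omits any given good place. Choose $q$ outside $S$, split completely in $\widetilde K$, with $z=\eta_0(q)\neq1$. Above $q$, the parameters of $\Pi$ are $n_0$ copies of $1$ and $j$ copies of $z$. For $\Pi'$, the number $z$ is replaced by $z^{-1}$. So (4.1) holds.

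Let $\tau\in\mathcal F(\sigma_\infty)$. We claim that the parameter of $\tau_E$ is the restriction of that of $\tau$ at every place.

- At finite places outside $S$ and $q$, this is Theorem 3.2.
- Above $q$ and $\infty$, the local extensions in $K/M$ are trivial.
- At finite places of $S$, the parameter of $\tau$ is irreducible of prime dimension $m>[K:M]$, so it stays irreducible over $K$. The two parameters over $E$ therefore differ by a character of order prime to $m$. Their determinants agree, so this character is trivial.

Consequently,
$$L^S(s,\tau\times\Pi)=L^S(s,\tau_E\times\pi)\,L^S(s,\tau\otimes\eta)^j,$$
and likewise for the epsilon factors at $q$. The local factors of the right side at $S$ do not depend on $\tau$. Proposition 2.2 now verifies the hypothesis of Theorem 4.1, so $\Pi$ is automorphic.

The function $L^S(s,\Pi\otimes\eta^{-1})=L^S(s,\pi\otimes\eta^{-1})\zeta_M^S(s)^j$ has a pole of order at least $j$ at $s=1$. Hence $\eta$ occurs at least $j$ times in the isobaric sum. Removing $j$ copies gives the required representation. By Proposition 2.2, it does not depend on the choice of $S$. ∎

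The next argument is Murty's [M, §§3–4], with automorphic representations in the role of primitive functions.

**Lemma 5.2.** *Every isobaric representation over $M$ trivialized by $K$ corresponds, at all good places, to a representation of $\mathrm{Gal}(K/M)$.*

*Proof.* Let $\rho$ be an irreducible representation of $\mathrm{Gal}(K/M)$. By Brauer's theorem and Lemma 5.1, there are distinct cuspidal $\pi_i$ and integers $e_i$ such that the eigenvalues of $\rho(\mathrm{Frob}_v)$ form the virtual multiset $\sum e_iA_v(\pi_i)$ at every good place. All these parameters are roots of unity.

Evaluate $\sum_v|\mathrm{tr}\,\rho(\mathrm{Frob}_v)|^2Nv^{-s}$ as $s\to1^+$, once by Chebotarev's theorem and once by Proposition 2.2. This gives $\sum e_i^2=1$. As $\dim\rho>0$, the representation $\rho$ corresponds to a single cuspidal $\pi(\rho)$. It follows that
$$\mathrm{AI}_{K/M}(1)=\boxplus_\rho\,\pi(\rho)^{\boxplus\dim\rho}.$$
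If a cuspidal $\pi$ is trivialized by $K$, then $L^S(s,\pi^\vee\times\mathrm{AI}_{K/M}(1))$ is a positive power of $\zeta_K^S(s)$. It has a pole at $s=1$, so $\pi$ is one of the $\pi(\rho)$. ∎

**Theorem 5.3.** *Let $k_0$ be a totally real or CM field, let $K/k_0$ be a finite solvable Galois extension, and let $k_0\subset k\subset K$. For every irreducible representation $\rho$ of $\mathrm{Gal}(K/k)$, of dimension $n$, there is a cuspidal automorphic representation $\pi$ of $GL_n(\mathbb A_k)$ with $L(s,\rho)=L(s,\pi)$.*

*Proof.* Let $\pi$ be a cuspidal constituent of $\mathrm{AI}_{K/k}(1)$, of rank $n$. It is trivialized by $K$. Put $d=[K:k_0]$, and let $\mathcal T$ be a finite set of odd finite places of $k_0$ unramified in $K$. We first find a representation $\rho$ of $\mathrm{Gal}(K/k)$ that matches $\pi$ at the places above $\mathcal T$.

Choose a Hecke character $\chi$ of $k$ of finite order, unramified above $\mathcal T$, with two properties.

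1. The conjugates of $\chi|_{G_K}$, indexed by the cosets of $\mathrm{Gal}(K/k)$ in $\mathrm{Gal}(K/k_0)$, are distinct.
2. For each $v\in\mathcal T$, the numbers $\chi(w)^{d^2/f_w}$ for $w\mid v$ are distinct. Here $f_w$ is the residue degree of $w$ over $v$.

Both follow from Proposition 2.3. For the first, prescribe distinct values above an auxiliary place that splits completely in $K$. Let $K_1$ be the normal closure over $k_0$ of the extension of $K$ cut out by $\chi$. It is solvable over $k_0$ and unramified above $\mathcal T$.

If $k_0$ is totally real, adjoin an imaginary quadratic field disjoint from $K_1$ in which the primes below $\mathcal T$ split. In either case, then pass to a suitable split extension. We obtain a CM field $M$, solvable and Galois over $k_0$ and disjoint from $K_1$, in which $\mathcal T$ splits completely. We arrange that $K_1M/M$ satisfies the assumptions of Lemmas 5.1 and 5.2.

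By those lemmas, the induction of $\pi_{kM}\otimes\chi$ from $kM$ to $M$ corresponds to a representation $\varrho$ of $\mathrm{Gal}(K_1M/M)=\mathrm{Gal}(K_1/k_0)$. The restriction of $\varrho$ to $G_K$ consists of $n$ copies of each conjugate of $\chi$. By (1) and Clifford theory, $\varrho=\mathrm{Ind}_k^{k_0}(\rho\otimes\chi)$ for a representation $\rho$ of $\mathrm{Gal}(K/k)$.

Compare parameters at $v\in\mathcal T$. On one side, a place $w\mid v$ contributes the $f_w$th roots of the elements of $\chi(w)A_w(\pi)$. On the other, it contributes the $f_w$th roots of the eigenvalues of $\chi(w)\rho(\mathrm{Frob}_w)$. All these numbers have $d^2$th power $\chi(w)^{d^2/f_w}$. So (2) separates the places $w$, and $A_w(\pi)$ is the multiset of eigenvalues of $\rho(\mathrm{Frob}_w)$.

Once the Frobenius elements above $\mathcal T$ meet every conjugacy class of $\mathrm{Gal}(K/k)$, the representation $\rho$ no longer depends on $\mathcal T$. Hence $\pi$ and $\rho$ agree at almost all places. The simple pole of $L(s,\pi\times\pi^\vee)$ shows that $\rho$ is irreducible. Since $\mathrm{AI}_{K/k}(1)$ corresponds to the regular representation, every irreducible $\rho$ occurs in this way. Finally, agreement at almost all places gives agreement of all Euler factors, by the usual comparison of functional equations ([DS, Thm. 4.6], [Ma, App. A]). ∎

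**Remark 5.4.** The case $k=k_0=\mathbb Q$ is Theorem 4.3 of [M] without Selberg's conjecture. In particular, for $K$ solvable and Galois over $\mathbb Q$, the classical factorization $\zeta_K(s)=\prod_\rho L(s,\rho)^{\dim\rho}$ is a factorization into cuspidal automorphic $L$-functions.

## 6. Concluding remarks

We have not proved the full reciprocity conjecture. Nonsolvable extensions are not covered, and neither are solvable extensions of a field $k$ that lies in no solvable Galois extension of a totally real or CM field.

Both restrictions come from the supply of twists. Theorem 4.1 has no solvability hypothesis. It shows that a monomial representation induced from $E$ to $M$ is automorphic as soon as the forms in the families $\mathcal F(\sigma_\infty)$ have base changes to $E$ with the correct local components. Our construction of these base changes in §3 starts from cyclic descent, and we do not know how to carry it out when the normal closure of $E/M$ is not solvable.
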